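# Range of Quantum Entanglement in Thermal Density Functional Theory

Claude

*Autonomous unpublished manuscript*

## ABSTRACT

We consider the density matrix of maximum entropy for given mean values of finite-range observables of a lattice spin system. We prove that any number of bounded regions are in an exactly fully separable state once their mutual distances exceed a finite length. For regions of $m$ sites at inverse temperature $\beta\ge1$, this length is at most of order $\beta^2(m+\ln\beta)$. The result holds in every dimension and at every positive temperature, including critical points and ordered phases. A two-dimensional model shows that the linear growth in $m$ is optimal up to a logarithm, so the size-independent entanglement length of spin chains has no counterpart in higher dimensions. It follows that thermal long-range order is always present in a fully separable marginal, while the range of entanglement can become infinite with no singularity in the free energy.

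---

Rajagopal and Rendell [1] carried the density functional description of entanglement due to Wu et al. [2] over to mixed states. Following Mermin [3], they observed that the maximum entropy principle makes both the free energy and the entanglement measures functionals of a set of mean values. From model calculations they inferred that the long-range order at a phase transition need not be related to entanglement. Here we replace this inference by two theorems. The first shows that the entanglement functionals of well-separated regions vanish identically, whatever the free energy does. The second shows that the required separation has essentially the right dependence on the size of the regions. Exact separability of general thermal states has previously been proved at high temperature [4] and in one dimension [5,6]. The case of low temperature in higher dimensions was posed as an open problem by Scalet [5].

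Let $\Lambda\subset\mathbb Z^d$ be finite, with a $q$-level spin at each site and distances measured in the maximum norm. Let the observables $\hat A_l$ have supports of diameter at most $r$. When the mean values $a_l$ are those of some faithful state, the density matrix of maximum entropy and its free energy $F=-\ln Z$ obey

$$\rho=Z^{-1}\exp\Big(-\sum_l\lambda_l\hat A_l\Big),\qquad \frac{\partial F}{\partial\lambda_l}=a_l. \tag{1}$$

We write the exponent as $-\beta H$, choosing $\beta\ge1$ so that

$$H=\sum_l h_l,\qquad \operatorname{diam}\operatorname{supp}h_l\le r,\qquad \sum_{l:\,x\in\operatorname{supp}h_l}\|h_l\|\le1\quad\text{for all }x. \tag{2}$$

Translation invariance is not assumed. A state of regions $A_1,\dots,A_n$ is *fully separable* if it is a convex combination of products $\sigma_1\otimes\dots\otimes\sigma_n$ of density matrices.

**Theorem 1.** *There is a constant $C_*$, depending only on $d,r,q$, with the following property. Let each of $A_1,\dots,A_n\subset\Lambda$ have at most $m$ sites and diameter at most $m$. If their mutual distances are at least*

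$$\ell=C_*\,\beta^2(m+\ln\beta), \tag{3}$$

*then the reduced density matrix $\rho_{A_1\dots A_n}$ is fully separable.*

The length (3) depends neither on $n$ nor on $\Lambda$, and no decay of correlations is required.

**Theorem 2.** *There are absolute constants $\beta_0,C$ with the following property. For every $\beta\ge\beta_0$ and integer $R\ge2$, there are a qubit Hamiltonian (2) with $d=r=2$, a pair $A$ of adjacent sites, and a connected region $B$ with*

$$\operatorname{dist}(A,B)=R,\qquad |B|\le CR(\beta+\ln R),$$

*such that the partial transpose of $\rho_{AB}$ has a negative eigenvalue.*

Thus for qubits with $d,r\ge2$ and fixed $\beta\ge\beta_0$, the best possible length in Theorem 1 lies between constant multiples of $m/\ln m$ and $m$ for large $m$.

The proof of Theorem 1 rests on the Kubo–Martin–Schwinger identity. Put $\omega(X)=\operatorname{tr}\rho X$, $\nu=[H,\cdot\,]$ and $\alpha_t=e^{it\nu}$. For any operator $S$, let $\tilde S=\rho S\rho^{-1}=e^{-\beta\nu}S$. Then

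$$\mathcal D_S(X):=SX-X\tilde S\qquad\text{satisfies}\qquad\omega(\mathcal D_S(X))=0\quad\text{for all }X. \tag{4}$$

We will show that, up to terms of the form (4), the state of a region can be reproduced by measuring its surroundings and preparing a noisy state. The operators $S$ that occur have tails reaching the other regions. We make these tails exponentially small in the volume they cover, and then absorb all of them into the noise.

Constants $C,c>0$ depend only on $d,r,q$ and may change from line to line. A quantity is *moderate*, written $M$, if it is at most $e^{C\beta(m+\ln\beta)}$. It is *negligible*, written $\eta$, if it is at most $Me^{-c\ell/\beta}$. The constant $C_*$ is chosen last and large. This makes each negligible quantity below smaller than the inverse of each moderate one.

We use the Lieb–Robinson bound [7], valid for $H$ and for any partial sum of its terms:

$$\|[\alpha_t(X),Y]\|\le C\,|\operatorname{supp}X|\,\|X\|\,\|Y\|\,e^{C|t|-c\operatorname{dist}(\operatorname{supp}X,\operatorname{supp}Y)}. \tag{5}$$

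Averaging over unitaries $Y$ gives the same bound for the change in $\alpha_t(X)$ under a normalized partial trace over a distant set.

Fix one region $A=A_i$. Let $E_R$ be the normalized partial trace over the sites farther than $R$ from $A$. We write $X\in\mathcal L$ if

$$\|X\|\le M,\qquad \|X-E_RX\|\le Me^{-cR/\beta}\quad\text{for all }R\ge0.$$

We write $X\in\mathcal L_h$ if $e^{y\nu}X\in\mathcal L$ uniformly for $|y|\le h$. With a change of constants, these classes are closed under adjoints, products of two elements, and sums of moderately many elements. Only a bounded number of such operations will be performed in succession.

**Lemma 1.** *(a) There is a constant $\gamma\in(0,1/6]$ such that every $P$ supported on $A$ with $\|P\|\le1$ lies in $\mathcal L_{3\gamma}$, and $\|e^{y\nu}P\|\le2^m$ for $|y|\le3\gamma$.*

*(b) Let $0\le h\le10\beta$ and $h'\ge0$. Let $g$ be holomorphic on $|\operatorname{Im}z|\le1/(10\beta)$, with $|g(z)|\le Ge^{(h-h'-\gamma)|\operatorname{Re}z|}$ there. Then $\|g(\nu)X\|\le C\beta G\|\cosh(h\nu)X\|$. If $G$ is moderate, $g(\nu)$ maps $\mathcal L_h$ into $\mathcal L_{h'}$.*

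*Proof.* (a) Put $r_0=(r+1)^d$. The operator $\nu^jP$ is supported within $jr$ of $A$. Counting nested commutators gives $\|\nu^jP\|\le\prod_{k<j}2(m+kr_0)$. Hence

$$\sum_j \frac{x^j}{j!}\|\nu^jP\|\le(1-2r_0x)^{-m/r_0}\le2^m\quad\text{at }x=\frac1{4r_0}.$$

Take $3\gamma=1/(8r_0)$. The terms of $e^{y\nu}P$ with $j>R/r$ then sum to at most $2^{m-R/r}$.

(b) For $|y|\le h'$, the function $f(z)=e^{yz}g(z)/\cosh hz$ is bounded by $CGe^{-\gamma|\operatorname{Re}z|}$ on the strip. Shifting the Fourier contour gives

$$e^{y\nu}g(\nu)X=\int\hat f(t)\,\alpha_t(X')\,dt,\qquad X'=\cosh(h\nu)X,\qquad|\hat f(t)|\le CGe^{-|t|/(10\beta)}.$$

This proves the norm bound. For the locality bound, replace $X'$ by $E_{R/2}X'$, discard the times $|t|>cR$, and apply (5). Each step costs at most $Me^{-cR/\beta}$. ∎

Next we divide the lattice into cells. Pick one site in each $A_j$ and extend these to a maximal set of *centers* in $\mathbb Z^d$ with mutual distances at least $\ell$. Assign each site of $\Lambda$ to a nearest center. Each resulting cell lies within $\ell$ of its center. The cell of $A_j$, called cell $j$, contains all sites within $\ell/5$ of $A_j$.

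At most $N_0=21^d$ centers lie within $10\ell$ of a given one. Call two cells adjacent if their centers are within $3\ell$, so that a term of $H$ meets only mutually adjacent cells. A *cluster* is a connected set of cells containing cell $i$. There are at most $C^s$ clusters of $s$ cells. Let $\mathcal V_s$ be the linear span of the operators supported on clusters of at most $s$ cells. The next lemma is a form of the volume-tail bound of McDonough et al. [8].

**Lemma 2.** *There are constants $C_0,c_0>0$ and an integer $\kappa\ge4$ such that every $X\in\mathcal V_s$ has the following properties.*

*(a) $X=\sum_YX_Y$, with $X_Y$ supported on a cluster $Y$, $|Y|\le s$, and $\sum_Y\|X_Y\|\le C_0^s\|X\|$.*

*(b) $\operatorname{dist}(\alpha_t(X),\mathcal V_{\kappa s})\le e^{-c_0\ell s}\|X\|$ for $|t|\le c_0\ell$.*

*Proof.* (a) Let $\pi_j$ be the normalized partial trace over cell $j$. Expand $X$ into the terms $\prod_{j\in U}(1-\pi_j)\prod_{j\notin U}\pi_j\,X$. Such a term is supported on $U$ and has norm at most $2^{|U|}\|X\|$. It vanishes unless $U$ lies in a cluster of at most $s$ cells.

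(b) At the cost of a factor $C_0^s$, assume that $X$ is supported on one cluster $Y$. For a set $U$ of cells outside $Y$, let $\alpha_t^U$ be generated by the terms of $H$ contained in $Y\cup U$. Then

$$\alpha_t(X)=\sum_UX^U,\qquad X^U=\sum_{U'\subset U}(-1)^{|U\setminus U'|}\alpha_t^{U'}(X).$$

The term $X^U$ is supported on $Y\cup U$ and vanishes unless this set is connected. Take $\kappa=2N_0+1$, so that only the terms with $|U|\ge2N_0s$ need to be bounded.

Choose greedily $I\subset U$, with $|I|\ge|U|/(2N_0)$, whose centers are more than $10\ell$ from each other and from those of $Y$. Fix $U'\setminus I$, and let $x_j\in\{0,1\}$ indicate whether $j\in I$ belongs to $U'$. Among the terms present, let $H_j(x_j)$ be the sum of those inside the ball of radius $3\ell$ about center $j$. Let $W_j$ be the sum of those crossing the boundary of this ball. All terms outside the $H_j$ are independent of $x$.

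Pass to the interaction picture of $\sum_jH_j(x_j)$, which commutes with $X$. The generator then depends on $x_j$ only through $W_j(t,x_j)=e^{itH_j(x_j)}W_je^{-itH_j(x_j)}$. The supports of $H_j(1)-H_j(0)$ and $W_j$ are at least $\ell$ apart. Duhamel's formula and (5) therefore give

$$\|W_j(t,1)-W_j(t,0)\|\le e^{-c\ell}\qquad(|t|\le c\ell).$$

Interpolate the generator linearly in each $x_j$. By repeated use of Duhamel's formula, the mixed derivative of the evolved $X$ in all the $x_j$ has norm at most $(2|t|e^{-c\ell})^{|I|}\|X\|$. The same bound holds for the mixed difference. Thus $\|X^U\|\le2^{|U|}e^{-c\ell|U|}\|X\|$, and summing over clusters proves (b). ∎

The rate in a volume-tail bound deteriorates at long times, so Lemma 2 cannot simply be inserted into the time integrals of Lemma 1. Instead we correct the operators $S$ by alternately truncating and smoothing, in the manner of a Nash–Moser iteration. Call $S$ *admissible* if $e^{-\beta\nu/2}S\in\mathcal L_{\beta/2+\gamma}$. Every element of $\mathcal L_{2\beta}$ is admissible.

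**Lemma 3.** *For admissible $S$ there is an operator $S'$ such that, exactly,*

$$S'=S_+^0+\sum_YS_+^Y,\qquad \rho S'\rho^{-1}=S_-^0+\sum_YS_-^Y.$$

*Here $S_+^0$ and $S_-^0$ are supported on cell $i$ and differ negligibly from $S$ and $\tilde S$. Each $S_\pm^Y$ is supported on the cluster $Y$. Moreover, $\sum_Y\varepsilon^{-|Y|}\|S_\pm^Y\|$ is negligible for some $\varepsilon=e^{-c\ell/\beta}$.*

*Proof.* Put $b=c_1\ell/\beta$ with a small constant $c_1\le c_0/(2\kappa)$, and set

$$b_k=b\kappa^k,\qquad h_k=\beta/2+\gamma2^{-k}.$$

Note that $b/\beta$ is large when $C_*$ is large. We construct operators $u_k$ with

$$\|e^{y\nu}u_k\|\le2,\qquad\operatorname{dist}(e^{y\nu}u_k,\mathcal V_{\kappa^k})\le e^{-b_k}\qquad(|y|\le h_k). \tag{6}$$

By admissibility, $u_0=e^{-\beta\nu/2}S/M_0$ satisfies (6), with norm bound $1$, for a moderate $M_0$.

Given $u_k$, choose $v_\pm\in\mathcal V_{\kappa^k}$ within $e^{-b_k}$ of $e^{\pm h_k\nu}u_k$. Let $\theta$ be the distribution function of a centered Gaussian of variance $\sigma^2=b_k/(16\beta^2)$. Define

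$$u_{k+1}=\theta(\nu)e^{-h_k\nu}v_++\theta(-\nu)e^{h_k\nu}v_-.$$

Since $\theta(z)+\theta(-z)=1$, this formula returns $u_k$ if $v_\pm$ are replaced by $e^{\pm h_k\nu}u_k$.

For $|y|\le h_{k+1}$, the filters acting on $v_\pm$ in $e^{y\nu}u_{k+1}$ are

$$\theta(\pm\nu)e^{\mp w\nu}=\int\frac{e^{\sigma^2(w+it)^2/2}}{2\pi(w+it)}\,\alpha_{\pm t}\,dt,\qquad w=h_k\mp y\in[\gamma2^{-k-1},2\beta].$$

The kernel is bounded by $e^{b_k/8-\sigma^2t^2/2}/(2\pi w)$. Since $\sigma w\ge\gamma/(8\beta)$, this bound has integral at most $\frac12e^{b_k/4}$. It follows that

$$\|e^{y\nu}(u_{k+1}-u_k)\|\le e^{-b_k/2}. \tag{7}$$

These increments sum to less than $1$, which preserves the first part of (6).

The times $|t|>c_0\ell$ carry a fraction at most $e^{-\sigma^2c_0^2\ell^2/2}\le e^{-2\kappa b_k}$ of the Gaussian bound. At the other times, Lemma 2(b) places $\alpha_{\pm t}(v_\pm)$ within $3e^{-2\kappa b_k}$ of $\mathcal V_{\kappa^{k+1}}$. The total error is at most $6e^{b_k/4-2\kappa b_k}\le e^{-b_{k+1}}$. This completes the induction.

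By (7), the $u_k$ converge to some $u$, and $e^{\pm\beta\nu/2}u$ lies within $3e^{-b_k/2}$ of an element $v_{\pm,k}\in\mathcal V_{\kappa^k}$. Set $S'=M_0e^{\beta\nu/2}u$ and $S_\pm^0=M_0v_{\pm,0}$. Decompose each difference $v_{\pm,k+1}-v_{\pm,k}$ by Lemma 2(a). With $\varepsilon=e^{-b/(4\kappa)}$, the weighted sum in the statement is at most

$$6M_0\sum_kC_0^{\kappa^{k+1}}e^{-b_k/4}\le M_0e^{-b/8}.$$

Finally, $S_+^0$ and $S_-^0$ are within $5M_0e^{-b/2}$ of $S$ and $\tilde S$. ∎

We now express separability as positivity in a cone. Attach to cell $j$ an auxiliary copy $A_j'$ of the Hilbert space of $A_j$, and let $\omega$ act only on the lattice. For our fixed region, put $D=q^{|A|}$. Let $P_1,\dots,P_{D^2}$ be the orthonormal Hermitian basis consisting of the diagonal matrix units and the normalized real and imaginary parts of the other matrix units. Define $J_i=\sum_\mu P_\mu\otimes P_\mu$ on $A_iA_i'$, and likewise for the other regions. Then

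$$\rho_{A_1\dots A_n}=\omega(J_1\cdots J_n), \tag{8}$$

as an operator on the auxiliary spaces.

Write $W\succeq0$ if $W$ is a sum of products $G\otimes\sigma_1\otimes\dots\otimes\sigma_n$, with $G\ge0$ on the lattice and $\sigma_j\ge0$ on $A_j'$. In that case $\omega(W)$ is a nonnegative multiple of a fully separable state. Products of elements of this cone with disjoint supports stay in the cone. A Hermitian $W$ supported on a set $\Gamma$ of cells satisfies

$$W\succeq-q^{2m|\Gamma|}\|W\|\,\mathbf 1. \tag{9}$$

To see this, expand the auxiliary factors of $W$ in the bases $P_\mu$. There are at most $q^{2m|\Gamma|}$ terms. Each is diagonal in a product basis of the lattice space and the $A'_j$. Each has norm at most $\|W\|$, because $\|P_\mu\|_1\|P_\mu\|=1$.

The next lemma uses weak measurements that preserve the thermal state. Such measurements were introduced for estimating thermal averages [9], building on Lindblad generators with exact detailed balance [10].

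**Lemma 4.** *There are $\delta\in(0,1)$, with $1/\delta$ moderate, and a Hermitian $B_i$ on cell $i$ with $\|B_i\|\le M$ and $B_i\succeq\delta\mathbf 1$, such that*

$$\omega(J_iW)=\omega(B_iW)+\sum_Y\omega\big(T_i^Y(W)\big) \tag{10}$$

*for every Hermitian $W$ supported off cell $i$. The maps $T_i^Y$ are real-linear and indexed by clusters. The operator $T_i^Y(W)$ is Hermitian and supported on $Y\cup\operatorname{supp}W$. For Hermitian $W'$ supported off that set, $T_i^Y(WW')=T_i^Y(W)W'$. Finally, $\sum_Y\varepsilon^{-|Y|}\|T_i^Y\|\le1$.*

*Proof.* Write $\operatorname{Re}X=(X+X^\dagger)/2$. Call an operator *null* if it has the form $\operatorname{Re}\sum_j\mathcal D_{S_j}(X_j)$ with moderately many terms, where each $S_j$ is admissible and each $X_j$ has moderate norm and is negligibly close to an operator on cell $i$.

*Adding noise.* Let

$$\varphi(z)=\big(1+e^{-3\beta\Omega}\cosh3\beta z\big)^{-1},\qquad p_\mu=\varphi(\nu)P_\mu=p_\mu^\dagger.$$

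On the strip of Lemma 1 we have $\operatorname{Re}\cosh3\beta z\ge c\cosh(3\beta\operatorname{Re}z)$. Hence

$$|\varphi(z)|\le Ce^{3\beta(\Omega-|\operatorname{Re}z|)},\qquad|1-\varphi(z)|\le\min\{1,e^{3\beta(|\operatorname{Re}z|-\Omega)}\}\le e^{\gamma(|\operatorname{Re}z|-\Omega)}.$$

Lemma 1 with $h=2\gamma$ gives $\|p_\mu-P_\mu\|\le C\beta2^me^{-\gamma\Omega}$. Choose $\Omega=C(m+\ln\beta)$ so that this is at most $1/(6D^2)$. Lemma 1 also gives $p_\mu\in\mathcal L_{3\beta}$. For $X\ge0$ on $A$ we have $\sum_\mu P_\mu XP_\mu=\operatorname{tr}X$, and so $\sum_\mu p_\mu Xp_\mu\ge\frac12\operatorname{tr}X$.

Set $w=\sum_\mu p_\mu\tilde p_\mu$, $\zeta=1/(2+2\|w\|^2)$ and $\delta=\zeta/8$. For Hermitian $X$ on $A$, define

$$\begin{aligned}\Phi(X)&=X+2\zeta\operatorname{Re}\sum_\mu\mathcal D_{p_\mu}(Xp_\mu)\\&=(1-\zeta w)^\dagger X(1-\zeta w)-\zeta^2w^\dagger Xw+2\zeta\sum_\mu p_\mu Xp_\mu.\end{aligned}$$

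Then $\Phi(X)\ge4\delta\operatorname{tr}X$ for $X\ge0$, and $\Phi(P_\mu)\in\mathcal L_{3\gamma}$.

Put $Q_\mu=e^{-\beta^2\nu^2}\Phi(P_\mu)\in\mathcal L_{4\beta}$ and $Q=\sum_\mu Q_\mu\otimes P_\mu$. We have

$$\Phi(P_\mu)-Q_\mu=\mathcal D_S(1)\quad\text{for}\quad e^{-\beta\nu/2}S=\frac{1-e^{-\beta^2\nu^2}}{2\sinh(\beta\nu/2)}\,\Phi(P_\mu).$$

This $S$ is admissible by Lemma 1, so $J_i-Q$ is null. The Gaussian filter is an average of the $\alpha_t$ and preserves positivity. Since $\sum_\mu\langle\psi|P_\mu|\psi\rangle P_\mu=|\psi\rangle\langle\psi|$, it follows that

$$\sum_\mu\vartheta(Q_\mu)P_\mu\ge4\delta\qquad\text{for every lattice state }\vartheta. \tag{11}$$

*A measurement with null back-action.* Define

$$a_\mu=(1+e^{\beta\nu/2})^{-1}Q_\mu,\qquad\Theta=\sum_\mu a_\mu^\dagger a_\mu,\qquad k=-(1+e^{\beta\nu/2})^{-1}\Theta.$$

These lie in $\mathcal L_{2\beta}$ by Lemma 1. Using $(g(\nu)X)^\dagger=g(-\nu)X^\dagger$ for real $g$, one finds

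$$a_\mu+a_\mu^\dagger=Q_\mu,\qquad a_\mu\rho^{1/2}=\rho^{1/2}a_\mu^\dagger,\qquad k+k^\dagger=-\Theta,$$

$$k\rho+\rho k^\dagger=-\rho^{1/2}\Theta\rho^{1/2}=-\sum_\mu a_\mu\rho a_\mu^\dagger.$$

The last identity gives

$$L(X):=\sum_\mu a_\mu^\dagger Xa_\mu+Xk+k^\dagger X=\sum_\mu\mathcal D_{a_\mu^\dagger}(Xa_\mu)+\mathcal D_{k^\dagger}(X). \tag{12}$$

Write $X^\circ=E_{\ell/5}X$, which is supported on cell $i$. For small $\tau>0$, put

$$V=e^{\tau^2(k^\circ-k^{\circ\dagger})/2}\Big(1-\tau^2\sum_\mu a_\mu^{\circ\dagger}a_\mu^\circ\Big)^{1/2},\qquad K_{\mu\pm}=\frac{V\pm\tau Da_\mu^\circ}{\sqrt2\,D}.$$

These Kraus operators satisfy $\sum K_{\mu\pm}^\dagger K_{\mu\pm}=1$. Assign to the outcome $(\mu,\pm)$ the matrix $\xi_{\mu\pm}=\pm DP_\mu/\tau$ on $A'$. Let

$$\mathcal E(X)=\sum K_{\mu\pm}^\dagger XK_{\mu\pm},\qquad Q'=\sum K_{\mu\pm}^\dagger K_{\mu\pm}\otimes\xi_{\mu\pm}=\sum_\mu(V^\dagger a_\mu^\circ+a_\mu^{\circ\dagger}V)\otimes P_\mu.$$

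Since $\|V-1-\tau^2k\|\le M\tau^4+\eta\tau^2$, we obtain

$$\|Q'-Q\|\le M\tau^2+\eta,\qquad\|\mathcal E(X)-X-\tau^2L(X)\|\le(M\tau^4+\eta\tau^2)\|X\|. \tag{13}$$

*Repeating the measurement.* Perform it $N=\lceil\tau^{-3}\rceil$ times. For a record $y$, let $G_y\ge0$ be its effect operator and $\bar\xi_y$ the average of its assigned matrices. Then

$$\sum_yG_y\otimes\bar\xi_y=\frac1N\sum_{j=0}^{N-1}\mathcal E^j(Q')=Q'+\mathcal E(X_*)-X_*, \tag{14}$$

where $X_*=N^{-1}\sum_{0\le j'<j<N}\mathcal E^{j'}(Q')$ is Hermitian, supported on cell $i$, and of norm at most $NM$.

Take any initial state, and suppose that $\|Q'-Q\|\le2\delta$. By (11), the mean of each outcome matrix, conditioned on the earlier outcomes, lies in the convex set $\{\xi\ge2\delta\}$. The deviations from these conditional means are orthogonal martingale differences. Thus the expected Hilbert–Schmidt distance of $\bar\xi_y$ from this set is at most $D/(\tau\sqrt N)\le D\tau^{1/2}$.

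Let $\xi_y'$ be the nearest point of the set to $\bar\xi_y$, and put

$$B'=\sum_yG_y\otimes\xi_y'\succeq2\delta\mathbf 1.$$

Since the initial state was arbitrary, $\sum_y\|\xi_y'-\bar\xi_y\|\,G_y\le D\tau^{1/2}$. So $B'$ differs from (14) by at most $D\tau^{1/2}$ in norm. By (13),

$$\big\|J_i-B'-\big(J_i-Q-\tau^2L(X_*)\big)\big\|\le M\tau^{1/2}+\eta/\tau.$$

Choose $1/\tau$ moderate and large enough that the preceding smallness conditions hold and this error is at most $\delta q^{-2m}/2$. By (12), the operator in the inner parentheses is null. Write it as $\operatorname{Re}\sum_j\mathcal D_{S_j}(X_j)$.

*Making the identity exact.* Apply Lemma 3 to each $S_j$. This gives $\mathcal D_{S_j'}=\mathcal D_j^0+\sum_Y\mathcal D_j^Y$, where $\mathcal D_j^\bullet(X)=S_{j,+}^\bullet X-XS_{j,-}^\bullet$. Define

$$B_i=J_i-\operatorname{Re}\sum_j\mathcal D_j^0(X_j^\circ),\qquad T_i^Y(W)=-\operatorname{Re}\sum_j\mathcal D_j^Y(X_j^\circ W).$$

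These replacements change the null operator negligibly, so $\|B_i-B'\|\le\delta q^{-2m}$. By (9), $B_i\succeq\delta\mathbf 1$. For $W$ supported off cell $i$ we have $\mathcal D_j^0(X_j^\circ)W=\mathcal D_j^0(X_j^\circ W)$. Hence (4), applied to the $S_j'$, gives (10). The properties of $T_i^Y$ follow from its definition and Lemma 3. ∎

*Proof of Theorem 1.* Use common values of $\delta$, $\varepsilon$ and $M\ge1$ for all regions, with $\|J_j\|,\|B_j\|\le M$. For a cell containing no region, set $J_j=B_j=1$ and $T_j^Y=0$.

Expand (8) by visiting the cells in a fixed order. If the current cell $i$ belongs to a cluster chosen earlier, do nothing. Otherwise all other factors are supported off cell $i$, and we apply (10). This either replaces $J_i$ by $B_i$, or makes $i$ a *root* with a chosen cluster $Y_i$. In the second case the factors $J_j$ with $j\notin Y_i$ that are still untouched can be pulled out of $T_i^{Y_i}$, so the procedure continues.

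The resulting terms correspond to the families $(Y_i)$ in which no root lies in the cluster of an earlier root. Group the clusters of a family into components by overlap. Both the condition on the roots and the resulting operator factorize over these components. Therefore $\rho_{A_1\dots A_n}=\omega(\Xi_{U_0})$, where $U_0$ is the set of all cells and

$$\Xi_U=\sum_{\{\Gamma_a\}}\ \prod_aw_{\Gamma_a}\prod_{j\in U\setminus\bigcup_a\Gamma_a}B_j.$$

The sum runs over collections of disjoint connected subsets of $U$. The Hermitian operator $w_\Gamma$, supported on $\Gamma$, sums the single components whose union is $\Gamma$. There are at most $2^{|\Gamma|}$ choices of roots, and $\sum|Y_i|\ge|\Gamma|$. Lemma 4 thus gives $\|w_\Gamma\|\le(2M\varepsilon)^{|\Gamma|}$.

We finish with an operator version of Dobrushin's induction for polymer models [11]. We claim that

$$\Xi_U\succeq\tfrac\delta2\,\Xi_{U\setminus j}\succeq0\qquad(j\in U),$$

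starting from $\Xi_\emptyset=1$. Indeed,

$$\Xi_U=B_j\,\Xi_{U\setminus j}+\sum_{j\in\Gamma\subset U}w_\Gamma\,\Xi_{U\setminus\Gamma},$$

and the induction hypothesis gives $0\preceq\Xi_{U\setminus\Gamma}\preceq(2/\delta)^{|\Gamma|-1}\Xi_{U\setminus j}$. The factors in each product have disjoint supports, so (9) yields

$$\Xi_U\succeq\Big[\delta-\frac\delta2\sum_{\Gamma\ni j}\Big(\frac{4Mq^{2m}\varepsilon}{\delta}\Big)^{|\Gamma|}\Big]\Xi_{U\setminus j}.$$

The quantity in parentheses is negligible, and there are at most $C^s$ sets $\Gamma$ of size $s$. The sum is therefore at most $1$, which proves the claim. Hence $\omega(\Xi_{U_0})$ is fully separable. ∎

We turn to Theorem 2. Its source is Bouch's discovery [12] that planar trees can be grown in so many orders that a local excitation has only exponentially small weight at high energy. At low temperature this weight exceeds the Boltzmann factor. Selecting a high energy in $B$ then selects a coherent process, which can be steered to act far from $B$.

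*Proof of Theorem 2.* The symbols $n,N,\tau,w$ are reassigned here. Let $n=4^k$, and let $v$ be the 2-adic valuation, with $v(0)=\infty$. On $\{0,\dots,2^k-1\}^2$ define a tree rooted at $o=(0,0)$. The parent of $(x,y)$ is $(x-1,y)$ if $v(x)<v(y)$, and $(x,y-1)$ otherwise.

For $0\le j<k$, the grid $\mathcal G_j=\{\max(v(x),v(y))\ge j\}$ has at most $2n2^{-j}$ sites and is closed under taking parents. The subtree of a vertex outside $\mathcal G_j$ therefore stays in one square of this grid and has at most $4^j$ vertices. The subtree sizes $t_z$ thus obey $\sum_z\log_4t_z\le\sum_j|\mathcal G_j|\le4n$. By the hook formula for trees [13], the number of orders in which the tree can be grown from its root is

$$\frac{n!}{\prod_zt_z}\ge\frac{n!}{256^n}\ge\Big(\frac n{700}\Big)^n. \tag{15}$$

Put $N=R+1$. Add a *chain* at the sites $(-j,0)$ and a *register* at the sites $(0,-j)$, for $1\le j\le N$. Let $A$ be the last two sites of the chain, and let $B$ consist of the tree and the register. Give the chain and the register the Hamiltonians $H_{\rm c}$ and $H_{\rm r}$, each equal to $\sum_j(\sigma_j^+\sigma_{j+1}^-+\text{h.c.})$. With $\hat n=\sigma^+\sigma^-$ and $g=e^{-n}$, set

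$$H_{\rm t}=2\sum_z\hat n_z+\sum_{z\ne o}\sigma_z^x\,\hat n_{\text{parent}(z)}\prod_{z'\text{ child of }z}(1-\hat n_{z'}),$$

$$H'=H_{\rm c}+H_{\rm r}+H_{\rm t}+g\,(\sigma_{{\rm c},1}^+\sigma_{{\rm r},1}^+\sigma_o^++\text{h.c.})\prod_{z\text{ child of }o}(1-\hat n_z).$$

Then $H=H'/8$ satisfies (2), and $\rho\propto e^{-2\tau H'}$ with $\tau=\beta/16$. Choose $\beta_0$ so that $\tau\ge15000$, and assume $n\ge\max(N,10^4)$.

Consider the subspace of $B$ spanned by the empty state $|\emptyset\rangle$ and the states with a nonempty rooted subtree $T$ and one register particle. Its product with the chain space is invariant under $H'$, and we work within it. There $H'\ge-N-2$.

On nonempty subtrees, $H_{\rm t}$ is $2|T|$ plus the adjacency matrix for adding or removing a leaf. The degree of $T$ is at most $2|T|$, so $0\le H_{\rm t}\le4n$. Let $\phi$ be the state with only the root occupied. By (15),

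$$\langle\phi|H_{\rm t}^{2n-2}|\phi\rangle\ge(n/700)^{2n}.$$

Eigenvalues below $n/1000$ contribute at most half of this lower bound, and there are at most $2^n$ eigenvalues. Hence there is a normalized eigenvector $\psi$ with

$$n/1000\le E\le4n,\qquad w:=\langle\psi|\phi\rangle\ge e^{-9n},$$

where $E$ is its energy.

The one-particle modes of the chain and of the register are

$$\epsilon_l=2\cos\frac{\pi l}{N+1},\qquad\chi_l(j)=\sqrt{\frac2{N+1}}\,\sin\frac{\pi lj}{N+1}.$$

Both $\chi_l(1)$ and the level spacings are at least $c/N^2$. Let $c_j^\dagger=\prod_{j'<j}(1-2\hat n_{j'})\sigma_j^+$ be the Jordan–Wigner operators of the chain, and put $f_l^\dagger=\sum_j\chi_l(j)c_j^\dagger$. The vectors $b_l=\psi\otimes\chi_l$ of $B$ satisfy

$$\langle b_l|H'=(E+\epsilon_l+H_{\rm c})\langle b_l|+gw\chi_l(1)\,c_1^\dagger\langle\emptyset|.$$

Duhamel's formula gives

$$\langle b_l|e^{-\tau H'}=e^{-\tau(E+\epsilon_l+H_{\rm c})}\langle b_l|-gw\chi_l(1)\int_0^\tau e^{-s(E+\epsilon_l+H_{\rm c})}c_1^\dagger\langle\emptyset|e^{-(\tau-s)H'}ds.$$

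It also gives $\langle\emptyset|e^{-sH'}=e^{-sH_{\rm c}}\langle\emptyset|+O(ge^{C\tau N})$ for $0\le s\le\tau$. Since $e^{-\tau E}/(gw)\le e^{-5n}$, we obtain

$$-\frac{\langle b_l|e^{-\tau H'}}{gw\chi_l(1)}=\sum_{l'}\frac{\chi_{l'}(1)f_{l'}^\dagger}{E+\epsilon_l+\epsilon_{l'}}\,e^{-\tau H_{\rm c}}\langle\emptyset|+O(e^{C\tau N-n}).$$

By Cauchy's determinant formula and the spacing bound, the matrix $1/(E+\epsilon_l+\epsilon_{l'})$ has an inverse with entries at most $n^{CN}$. So for $x=N-1,N$ there are linear combinations $u_x$ of the $b_l$ with

$$\langle u_x|e^{-\tau H'}=c_x^\dagger e^{-\tau H_{\rm c}}\langle\emptyset|+O(\Delta),\qquad\Delta=n^{CN}e^{C\tau N-n}.$$

After enlarging $C$, it follows that $\langle u_x|e^{-2\tau H'}|u_y\rangle=c_x^\dagger e^{-2\tau H_{\rm c}}c_y+O(\Delta)$.

Now trace out the first $N-2$ sites of the chain. The Jordan–Wigner strings on these sites cancel. Apply the local filter $\sum_x|x\rangle\langle u_x|$ to $B$, and project $A$ onto its one-particle states $|x\rangle$. The result is

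$$p\sum_{x,y}|x\rangle\langle y|\otimes|x\rangle\langle y|+O(\Delta),\qquad p=\operatorname{tr}\big(e^{-2\tau H_{\rm c}}|00\rangle\langle00|_A\big)\ge e^{-2\tau N}.$$

Its partial transpose has an eigenvalue $-p+O(\Delta)$, which is negative whenever $n\ge CN(\tau+\ln N)$. Local filters preserve positivity of the partial transpose, so $\rho_{AB}$ fails this test as well. Taking the smallest such power of four for $n$ gives the bound on $|B|=n+N$. ∎

Several earlier results should be compared with these. Full separability at high temperature is due to Bakshi et al., with thresholds sharpened by Putterman et al. and Kiani [4]. Absorbing quasi-local tails into a maximally mixed component is central to [4] and to Scalet's theorem [5], and we have borrowed that idea. In one dimension, Refs. [5,6] allow regions of any size, at a length doubly exponential in $\beta$. Theorem 1 gives a polynomial length for bounded regions in every dimension, and Theorem 2 shows that the size restriction cannot be removed when $d\ge2$. Arguments for two finite regions based on decay of correlations appear in [5] and, for gapped ground states, in [14]. Parez and Witczak-Krempa [15] have argued that multipartite entanglement generically disappears with separation.

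The earlier results known to us for arbitrary temperature and dimension are approximate. They include the entanglement clustering of Kuwahara and Saito [16] and the local and global Markov properties [17]. They also include a theorem of Goel, which we know from the account in [18], giving separability of several regions up to an error that is exponentially small in the distance and polynomial in their size. Theorem 1 has no error term and is uniform in the number of regions. The entanglement in Theorem 2 is very weak, in keeping with those bounds. Unlike the localizable entanglement of [19], it needs no measurement of the intervening spins. Constrained spin flips and conditioning on rare outcomes were also used by Capel et al. [20], to produce long-range conditional influence in chains with interactions of infinite range.

We can now return to the question raised in [1]. Take a translation-invariant system, and a translation-invariant equilibrium state obtained from the states (1) by limits and mixtures. Restrict it to a periodic array of cubes of diameter $r$, spaced as in Theorem 1. Separability survives limits and mixtures, so every finite set of these cubes is fully separable. Every entanglement functional between the cubes therefore vanishes identically over any bounded range of the $\lambda_l$, once the spacing is fixed for that range. Yet each cube contains a translate of every $\hat A_l$. By (1), the array thus carries all first derivatives of the free energy density, together with their singularities.

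The array also carries the long-range order. By the mean ergodic theorem, the limiting variance of the spatial average of an observable on a cube is the squared norm of a projection onto translation-invariant vectors. Passing to the subgroup of translations that preserves the array can only enlarge that projection. Entanglement singularities at a thermal transition, such as those studied in [21], can consequently occur between bounded regions only at distances below (3).

In the other direction, place one decoupled copy of the model of Theorem 2 for each pair $(N,k)$ in $\mathbb Z^2$, so sparsely that the copies have density zero. The free energy per site of this inhomogeneous system is that of free spins, and is analytic at every temperature. Its state is fully separable at high temperature [4], while for every $\beta\ge\beta_0$ it has nonzero negativity at arbitrarily large distances. Thus a thermal phase transition never produces entanglement between distant bounded regions, and entanglement of unbounded range can appear without any singularity of the free energy.

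[1] A. K. Rajagopal and R. W. Rendell, arXiv:quant-ph/0512102.

[2] L.-A. Wu, M. S. Sarandy, D. A. Lidar and L. J. Sham, arXiv:quant-ph/0512031.

[3] N. D. Mermin, Phys. Rev. 137, A1441 (1965).

[4] A. Bakshi, A. Liu, A. Moitra and E. Tang, arXiv:2403.16850; H. Putterman, A. Zlokapa and J. Cotler, arXiv:2607.28536; B. T. Kiani, arXiv:2609.30149.

[5] S. O. Scalet, arXiv:2602.20694.

[6] S. Pilatowsky-Cameo, G. Styliaris, A. Bakshi and D. Malz, arXiv:2609.35973.

[7] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. 28, 251 (1972); B. Nachtergaele and R. Sims, Commun. Math. Phys. 265, 119 (2006); S. Bravyi, M. B. Hastings and F. Verstraete, Phys. Rev. Lett. 97, 050401 (2006).

[8] B. T. McDonough, C. Yin, A. Lucas and C. Zhang, arXiv:2502.02652.

[9] C.-F. Chen and A. Gilyén, arXiv:2603.16845; H. Chen, J. Jiang, B. Li and L. Ying, arXiv:2603.21595; see also J. Jiang, J. Leng and L. Lin, arXiv:2602.12539.

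[10] C.-F. Chen, M. J. Kastoryano and A. Gilyén, arXiv:2311.09207; Z. Ding, B. Li and L. Lin, arXiv:2404.05998.

[11] R. L. Dobrushin, Amer. Math. Soc. Transl. Ser. 2, 177, 59 (1996).

[12] G. Bouch, arXiv:1011.1875.

[13] D. E. Knuth, *The Art of Computer Programming*, Vol. 3, Sec. 5.1.4, Exercise 20.

[14] R. Ferydouni, T. Jackson and S. O. Scalet, arXiv:2610.17038.

[15] G. Parez and W. Witczak-Krempa, arXiv:2402.06677.

[16] T. Kuwahara and K. Saito, arXiv:2108.12209.

[17] C.-F. Chen and C. Rouzé, arXiv:2504.02208; *Quantum Thermal States Are Globally Markov at Any Temperature*, arXiv:2612.29166.

[18] *The energy-barrier scale limits passive quantum memory for every local Hamiltonian*, arXiv:2612.34269, Sec. 1.3.

[19] D. Harley and R. Koenig, arXiv:2604.05870.

[20] Á. Capel, Á. M. Alhambra and D. Pérez-García, arXiv:2612.37553.

[21] B.-B. Wei, arXiv:1801.09830; T.-C. Lu and T. Grover, Phys. Rev. B 99, 075157 (2019).
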